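# Finite-time blow-up at a no-slip wall for the compressible Navier–Stokes and Navier–Stokes/Cahn–Hilliard equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct strong solutions of the unforced barotropic compressible Navier–Stokes equations, with constant viscosities, whose density becomes infinite in finite time. The construction works in two and three dimensions, for every adiabatic exponent $\gamma\ge1$, and in every smooth bounded domain with the no-slip condition. It also works for the Navier–Stokes/Cahn–Hilliard system, so the local solutions of Li, Yin and Zheng need not be global. The initial data approximate any smooth state with positive density in the energy norm, including a constant equilibrium. The singularity is produced by pressure and viscosity at the wall, and the velocity stays bounded.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be smooth, bounded and connected. We consider

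$$
\begin{gathered}
\rho_t+\operatorname{div}(\rho u)=0,\qquad
\rho(u_t+u\cdot\nabla u)-\mathcal Lu+\nabla\rho^\gamma=-\Delta\phi\,\nabla\phi,\\
\rho(\phi_t+u\cdot\nabla\phi)=\Delta\mu,\qquad
\rho\mu=-\Delta\phi+\rho\Psi'(\phi),\\
u=0,\quad \partial_n\phi=\partial_n\mu=0\quad\text{on }\partial\Omega .
\end{gathered}\tag{1.1}
$$

Here $\Psi(\phi)=\frac14(\phi^2-1)^2$ and $\mathcal L=\nu\Delta+\nu'\nabla\operatorname{div}$, with $\nu>0$ and $\nu'\ge0$. This covers all physical viscosities. When $\phi$ is constant, (1.1) is the barotropic compressible Navier–Stokes system.

Let $q>d$. A *strong solution on $[0,T)$* is a solution with $\rho\ge0$ such that, on every $[0,T']$ with $T'<T$,

$$
\begin{gathered}
\rho\in L^\infty W^{1,q},\quad \rho_t,\ \sqrt\rho\,u_t\in L^\infty L^2,\quad
u\in L^\infty H^2\cap L^2W^{2,q},\quad u_t\in L^2H^1_0,\\
\phi\in L^\infty H^3,\quad \phi_t\in L^\infty H^1,\quad
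\mu\in L^\infty H^2,\quad \mu_t\in L^2H^1 .
\end{gathered}\tag{1.2}
$$

Data $(\rho,u,\phi,\mu)\in W^{1,q}\times H^2\times H^3\times H^3$ are *compatible* if they satisfy the boundary conditions, the equation for $\rho\mu$, and
$$\mathcal Lu-\nabla\rho^\gamma-\Delta\phi\nabla\phi\in\sqrt\rho\,L^2,\qquad \Delta\mu\in\rho\,H^1 .$$
Li, Yin and Zheng [1] proved that for $d=3$, $\gamma>1$ and $3<q<6$, compatible data of positive mass generate a unique local strong solution. The single-phase result is due to Cho, Choe and Kim [3]. The uniqueness proof in [1, §5.3] also applies when $d=2$ or $\gamma=1$. We show that these solutions can break down.

### Previous results

*Blow-up.* Merle, Raphaël, Rodnianski and Szeftel [4] constructed smooth imploding Navier–Stokes solutions in three dimensions; see also [5, 6, 7]. These are perturbations of self-similar Euler implosions. They require $\gamma<1+2/\sqrt3$, and the velocity becomes unbounded. Implosion has since been obtained for degenerate viscosities [8] and for the full system [9]. The results of Xin, Luo–Xin and Xin–Yan (see [10]) are of a different kind: they use open vacuum regions to exclude global solutions in certain classes, and do not construct a singularity. For the two-phase system, blow-up criteria are given in [2].

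*Global existence.* Data of small energy give global solutions, even with vacuum, in the whole space [11] and under slip conditions [12]. In a simply connected three-dimensional domain with slip conditions, Xu and Zhong [13] prove global existence for $0\le\rho_0\in W^{1,q}$, $3<q<6$, whenever
$$\|\nabla u_0\|_2^2+\Big\|\rho_0^\gamma-\frac1{|\Omega|}\int_\Omega\rho_0^\gamma\Big\|_2^2\le\varepsilon_0 .\tag{1.3}$$
Their threshold depends on the data only through the mean and the upper bound of $\rho_0$. Under the no-slip condition, Fan and Li [14] obtain global solutions of small energy when the density is positive and more regular near the wall. With vacuum allowed up to the wall, Wang and Zhong [15] obtain weak solutions whose density is controlled in a finite Lebesgue space.

### The result

**Theorem.** *Let $d\in\{2,3\}$, $\gamma\ge1$ and $x_0\in\partial\Omega$. Let $\bar\rho,\bar u,\bar\phi\in C^\infty(\overline\Omega)$, with $\bar\rho>0$ on $\overline\Omega$ and $\bar u=0$, $\partial_n\bar\phi=0$ on $\partial\Omega$. There is a constant $C$ with the following property. For every sufficiently small $\alpha>0$ there are $T\in(\alpha/2,\alpha)$ and a strong solution of (1.1) on $[0,T)$, with $q=d+\alpha$ and compatible initial data, such that:*

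**(a)** *The density blows up at time $T$:*
$$\frac{C^{-1}\alpha}{T-t}\le\|\rho(t)\|_\infty^\gamma\le\frac{C\alpha}{T-t}.$$

**(b)** *For $t<T$ the density vanishes only at $x_0$, and*
$$\rho(t,x)\le C|x-x_0|^{-\alpha/\gamma},\qquad \|u(t)\|_{W^{1,4}}+\|\phi(t)\|_{W^{2,4}}\le C .$$
*For $x\ne x_0$, $\lim_{t\to T}\rho(t,x)\ge C^{-1}|x-x_0|^{-\alpha/\gamma}$.*

**(c)** *The initial data satisfy $\rho(0)\le C$ and $\int\rho(0)=\int\bar\rho$. As $\alpha\to0$,*
$$(\rho,u,\phi)(0)\to(\bar\rho,\bar u,\bar\phi)\quad\text{in }L^p\times H^1\times H^2\quad\text{for every }p<\infty .$$

**(d)** *If $\bar\phi$ is constant, then $\phi\equiv\bar\phi$, and $(\rho,u)$ solves the barotropic compressible Navier–Stokes equations.*

To my knowledge, this is the first construction of density blow-up for the unforced barotropic equations with constant viscosities in each of three settings: in two dimensions, for $\gamma\ge1+2/\sqrt3$, and at arbitrarily small energy relative to a constant equilibrium. It also appears to be the first for (1.1) with a nonconstant phase field.

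Two consequences are immediate.

* Take $\bar\rho,\bar\phi$ constant and $\bar u=0$. The left side of (1.3) tends to zero, while the mean density and the upper bound stay fixed. So **the small-data theorem valid for slip conditions is false for the no-slip condition.**
* For any $p<\infty$, a bound on $\|\rho\|_p+\|u\|_\infty$ does not prevent blow-up. In the whole space, under a restriction on the viscosities, a sufficiently high Lebesgue norm of $\rho$ does prevent it [16].

The data lie in the standard well-posedness class, but $q$ is close to $d$ and there is one vacuum point. We make no claim about $C^\infty$ data, strictly positive densities, or stability.

### The mechanism

At a no-slip wall, the leading part of $\nabla u$ can have nonzero trace. Excess pressure near the normal axis compresses the fluid at all smaller scales towards the wall. This raises the pressure at those scales, and the process repeats.

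We prescribe a pressure of size $|x-x_0|^{-\alpha}$ at the *final* time. We solve the continuity equation backward and the other equations forward, and find a fixed point. Backward in time the fluid expands away from the wall. A suitable angular profile makes the expansion so strong that the density lies in $W^{1,q}$ at all earlier times.

The small homogeneity exponent is an idea of Elgindi [17]. Lemma 1 is an analogue of the key lemmas of Kiselev–Šverák [18] and of [17]. We also use the velocity splitting of Sun–Wang–Zhang [19] and Hoff's material derivative estimates [20]. Constructing a solution from its singular time is in the spirit of Merle [21]. Standard regularity theory for the Lamé and Neumann problems [22] is used freely.

**Notation.** We take $x_0=0$, with inner normal $e_d$, and fix $D$ with $\overline\Omega\subset B_D$. Write $x=(x',x_d)$, $\Pi=e_d\otimes e_d$, $(\nabla u)_{ij}=\partial_ju_i$ and $\sigma=1-d/4\in\{\frac14,\frac12\}$. Matrices carry the operator norm. A *dyadic* radius is $r=2^{-j}D$ with $j\ge0$, and $S_r=\Omega\cap\{r/2<|x|<2r\}$.

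## 2. The Lamé system near a boundary point

Put $\beta=\nu'/(2\nu+\nu')<1$, $\nu_j=\nu$ for $j<d$, and $\nu_d=\nu+\nu'$. The classical Poisson kernel of $\mathcal L$ in the half-space has columns
$$\Phi^j(x)=\frac2{|\mathbb S^{d-1}|}\Big(\frac{x_d}{|x|^d}e_j-\beta x_d\nabla\frac{x_j}{|x|^d}\Big).$$
A direct computation gives $\mathcal L\Phi^j=0$ away from $0$, and $\int\Phi^j(x',x_d)\,dx'=e_j$ for $x_d>0$. Define a vector field $\mathcal K$ by
$$\mathcal K_j=\nu_j^{-1}\operatorname{div}\Phi^j=c_j\,\partial_j\frac{x_d}{|x|^d},\qquad c_j=\frac{2(1-\beta)}{\nu_j|\mathbb S^{d-1}|}>0 .$$
If $\tilde U\in W^{2,4}(\mathbb R^d_+)$ has bounded support and zero trace, then
$$\nu_j\,\partial_d\tilde U_j(0)=-\int_{\mathbb R^d_+}\mathcal L\tilde U\cdot\Phi^j .\tag{2.1}$$
To see this, apply Green's formula with $\Phi^j(\cdot+\epsilon e_d)$ and let $\epsilon\to0$. The boundary values form an approximate identity, $\nabla\tilde U$ is continuous, and $|x|^{1-d}\in L^{4/3}_{\rm loc}$.

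**Lemma 1.** *Let $B>0$ be nonincreasing on $(0,D]$, with $B(r)\le(\ell/r)^{1/8}B(\ell)$ for $r\le\ell$. Suppose that, for all dyadic $r$,*
$$\|P\|_{L^\infty(S_r)}+r^\sigma\|\nabla P\|_{L^4(S_r)}\le B(r).$$
*Let $U\in H^1_0$ solve $\mathcal LU=\nabla P$. Then, with $C=C(\Omega,\nu,\nu')$,*
$$\ell^\sigma\|\nabla^2U\|_{L^4(\Omega\setminus B_\ell)}\le CB(\ell),\qquad
\Big|\nabla U(x)-\Big(\int_{\Omega\setminus B_{|x|}}P\mathcal K\Big)\otimes e_d\Big|\le CB(|x|).$$

*Proof.* Use a smooth dyadic partition of unity to write $P=\sum P_r$, with $P_r$ supported in $S_r$. Let $U=\sum U_r$ be the corresponding decomposition, and put $b=B(r)$.

The energy and $W^{2,4}$ estimates give $\|\nabla U_r\|_2\le Cbr^{d/2}$ and $\|U_r\|_{W^{2,4}}\le Cbr^{-\sigma}$. By Morrey's inequality,
$$\|\nabla U_r\|_\infty\le Cb,\qquad |\nabla U_r(x)-\nabla U_r(0)|\le Cb\,(|x|/r)^\sigma .\tag{2.2}$$
For $|x|\ge8r$ we have $\mathcal LU_r=0$ in $\Omega\cap B_{|x|/2}(x)$. Local interior and boundary estimates give
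$$|\nabla U_r(x)|+|x||\nabla^2U_r(x)|\le C|x|^{-d/2}\|\nabla U_r\|_2\le Cb\,r/|x| .\tag{2.3}$$
Integrating from $0$ gives $\|U_r\|_\infty\le Cbr^{1/2}$.

By the boundary condition, $\nabla U_r(0)=\partial_dU_r(0)\otimes e_d$. We claim that
$$\partial_dU_r(0)=\int_\Omega P_r\mathcal K+O(br^{1/2}).\tag{2.4}$$
Only small $r$ need be considered. Flatten the boundary by $F(x)=(x',x_d-h(x'))$, where $h(x')=O(|x'|^2)$. This map has Jacobian one. Let $\tilde U\circ F$ be $U_r$ times a fixed cutoff equal to one near $0$. Then
$$(\mathcal L\tilde U)\circ F=\nabla P_r+O\big(|x||\nabla^2U_r|+|\nabla U_r|+|U_r|\big).$$
By the bounds above, the error has integral $O(br^{1/2})$ against $|x|^{1-d}$. Apply (2.1) and integrate the main term by parts. The field $\Phi^j\circ F$ vanishes on the boundary away from $0$, and its divergence is $\operatorname{div}\Phi^j+O(|x|^{1-d})$. This proves (2.4).

Now sum (2.2) and (2.4) over $r\ge|x|$, and sum $|\nabla U_r(x)|\le CB(r)r/|x|$ over $r<|x|$. The errors form geometric series bounded by $CB(|x|)$. Replacing $\sum_{r\ge|x|}P_r$ by $P\mathbf 1_{\Omega\setminus B_{|x|}}$ costs another $CB(|x|)$. This proves the second estimate.

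For the first estimate, sum the $W^{2,4}$ bound over $r\ge\ell/8$ and (2.3) over $r<\ell/8$. ∎

## 3. The angular profile

For $0\le\chi\in C_c^\infty(\mathbb R)$, let
$$\Theta(y)=1+\chi\big(\log(|y'|/|y_d|)\big).$$
This function is smooth on $\mathbb R^d\setminus\{0\}$, homogeneous of degree zero, and even in $y'$. Integrating over the upper unit hemisphere, define
$$G(k)=c_d\,\bar\rho(0)^\gamma e^{-\gamma k}g(k),\qquad
g(k)=\int_{\mathbb S^{d-1}_+}\Theta(z',e^{-k}z_d)\,(d\,z_d^2-1)\,dS(z).$$
The number $G(k)$ measures the compression produced by a shell that has been stretched by the factor $e^k$ in the normal direction. Since $d\,z_d^2-1$ has mean zero,
$$g(k)=\int_{\mathbb S^{d-1}_+}\chi\big(\log(|z'|/z_d)+k\big)(d\,z_d^2-1)\,dS(z).\tag{3.1}$$
In particular, $g$ and $g'$ are bounded.

**Lemma 2.** *For every $M\ge2$ one can choose $\chi$ so that*
$$(\xi k')'=G(k),\qquad k(0)=0,$$
*has a solution $k\in C^2[0,\infty)$ satisfying*
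$$0<k'\le\frac C{1+\xi},\qquad k\ge M\log(1+\xi)-C,\qquad |G(k)|+|G'(k)|\le\frac C{(1+\xi)^2}.$$

*Proof.* Start with any nonzero $\chi\ge0$. By (3.1), $g$ is positive for large positive $k$ and negative for large negative $k$. So it has a largest zero. Translating $\chi$ translates $g$, and we place this zero at $-\epsilon$, where $0<\epsilon<1$. Then, for $k\ge0$,
$$0<G(k)\le C_1(\epsilon+k),\qquad \int_1^2G\ge c_*>0,$$
with $C_1$ and $c_*$ independent of $\epsilon$.

The equation is equivalent to $k'(\xi)=\int_0^1G(k(\tau\xi))\,d\tau$. Since $G$ is positive, bounded and Lipschitz on $[0,\infty)$, Picard iteration gives a global increasing solution. The function $\xi k'$ is positive and increasing for $\xi>0$, so $k\to\infty$.

We have $k'\le C_1(\epsilon+k)$. Hence $k\le1$ up to $\xi_\epsilon=C_1^{-1}\log(1/\epsilon)$. Integrating the identity $((\xi k')^2)'=2\xi G(k)k'$ gives
$$(\xi k')^2\ge2c_*\xi_\epsilon\quad\text{once }k\ge2 .$$
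Choose $\epsilon$ so that the right side exceeds $M^2$. This gives the lower bound for $k$, and hence the bounds for $G(k)$ and $G'(k)$. Finally, $k'$ and $\xi k'=\int_0^\xi G(k)$ are both bounded. ∎

## 4. Trial velocities and their densities

### Parameters

Choose $L=L(\Omega)\ge1$ such that $\|\nabla w\|_\infty\le L\|w\|_{W^{2,4}}$, and such that a shortest path in $\overline\Omega$ from $0$ to any $x$ has length at most $L|x|$. Put $m=9L^2$. Fix $\chi$ and $k$ by Lemma 2 with $M=80m$.

We shall choose $N\ge2$ large, then $A\ge1$ large, and then $\alpha$ small. All statements below assume $\alpha\le\alpha_0(N,A)$. **The constants $c,C$ never depend on $N$, $A$, $\alpha$ or the trial velocity.** Constants $C_N$ may also depend on $N$.

We work on $0\le t<\alpha$ and also use the backward time $s=1-t/\alpha$. For $0\le s\le1$ and $0<r\le D$, define
$$R=(D/r)^\alpha,\qquad H=1+sR,\qquad W=\frac RH,\qquad Q=H^m,$$
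$$K=e^{k(s(R-1))},\qquad \Lambda=\partial_s\log K,\qquad \eta=\min\{1,(H/N)^A\},\qquad E=\eta W .$$
Here $K$ is the expected stretching factor, $\Lambda$ is its rate, and $E$ is the error we allow in that rate.

Since $H/2\le1+s(R-1)\le H$, Lemma 2 gives
$$\Lambda=\int_1^RG\big(k(s(R'-1))\big)\,dR',\qquad cQ^{80}\le K\le H^C,\tag{4.1}$$
$$0\le\Lambda\le C\min\{W,R-1\},\qquad |\partial_R\Lambda|\le CH^{-2},\qquad r|\partial_r\Lambda|+r^2|\partial_r^2\Lambda|\le C\alpha W.\tag{4.2}$$
We also have $W\ge\frac12$, $N^{-A}W\le E\le W$, $-\alpha\le r\partial_r\log W\le0$ and $|r\partial_r\log E|\le(A+1)\alpha$. Each of $R,H,Q,K$ varies by at most a factor $C$ on a shell $S_r$.

### The trial set

Let $\mathcal C$ be the set of pairs $(V,w)\in L^2(0,\alpha;H^1_0)^2$ such that, for almost every $t$, all $x\in\Omega$ and all $r\in(0,D]$,
$$|\alpha\nabla V(x)+\Lambda(s,|x|)\Pi|\le E(s,|x|),\qquad \alpha r^\sigma\|\nabla^2V\|_{L^4(\Omega\setminus B_r)}\le W(s,r),\tag{4.3}$$
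and such that, with $v=V+w$,
$$\|w\|_{L^2(0,\alpha;W^{2,4})}\le\alpha^{-1/4},\qquad \|\nabla v\|_{L^\infty(0,\alpha;L^4)}\le\alpha^{-1/4}.\tag{4.4}$$
This set is bounded, convex and closed. It is therefore compact and metrizable in the weak topology.

It is also nonempty. Take a smooth function $h$ vanishing on $\partial\Omega$ with $\nabla h(0)=e_d$, and set $V=-\alpha^{-1}\Lambda he_d$, $w=0$. By (4.2), $\Lambda\le C\alpha R\log(D/r)$. It follows that both left sides in (4.3) are at most $C\alpha W$, and that $\|\nabla V\|_4\le C$.

Fix $(V,w)\in\mathcal C$ and put $\omega(s)=\alpha\|w(t)\|_{W^{2,4}}$. Then $\int_0^1\omega\,ds\le\alpha^{1/4}$. Let $X$ be the backward flow:
$$\partial_sX=-\alpha v(X),\qquad X(0,y)=y,\qquad J=\det DX .$$

**Lemma 3.** *For each $s$, $X(s,\cdot)$ is a $C^1$ diffeomorphism of $\overline\Omega\setminus\{0\}$. Evaluate radial functions at $|y|$, and set $I(s,y)=m\int_0^s(E+\omega)\,ds'$. Then*
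$$e^I\le CQ,\qquad I\le\frac mA\Big(\frac HN\Big)^A+m\alpha^{1/4},\tag{4.5}$$
$$e^{-I}|y|\le|X|\le e^IK|y|,\qquad |\log(J/K)|\le3I,\qquad |(X',X_d/K)-y|\le Ie^IK|y| .\tag{4.6}$$
*Moreover, $|DX(s')DX(s)^{-1}|\le e^{I}$ for $s'\le s$.*

*Proof.* Let $\Gamma:[0,1]\to\overline\Omega$ be a shortest path from $0$ to $x$, with constant speed. Then $|\Gamma'|\le L|x|$ and $\tau|x|/L\le|\Gamma(\tau)|\le L\tau|x|$. The bounds on the radial derivatives give
$$E(s,|\Gamma(\tau)|)+|\Lambda(s,|\Gamma(\tau)|)-\Lambda(s,|x|)|\le2(L/\tau)^{1/2}E(s,|x|).$$
Integrating $\nabla v$ along $\Gamma$ and using $v(0)=0$, we get
$$|\alpha v(x)+\Lambda(s,|x|)\Pi x|\le4L^2|x|\big(E(s,|x|)+\omega\big).\tag{4.7}$$

Between positive values of $s$, the field $v$ is Lipschitz with integrable constant and vanishes on $\partial\Omega$. So its flow is well defined there. Along a trajectory other than $0$, the quantity $p=(|X|/D)^\alpha$ satisfies $W(s,|X|)=1/(s+p)$ and
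$$|p'|\le C\alpha\,p\Big(\frac1{s+p}+\omega\Big).$$
Consequently $p(s)\ge\frac12p(1)s^{1/2}$, the limit $p(0)$ exists, and
$$|p(s)-p(0)|\le C\alpha\,(s+p(0)).\tag{4.8}$$
These two inequalities exclude $p(0)=0$. So the trajectory stays away from the origin up to $s=0$. Away from the origin, $v$ is $L^2$ in time with values in $W^{2,4}\subset C^1$. This proves the diffeomorphism property.

Next we replace $|X|$ by $|y|$ in the radial functions. By (4.8), $W(s,|X|)=(1+O(\alpha))W(s,|y|)$. By (4.2), $|\partial_p\Lambda|\le CW^2$, so
$$|\Lambda(s,|X|)-\Lambda(s,|y|)|\le C\alpha W(s,|y|)\le E(s,|y|).$$
Also $E(s,|X|)\le2E(s,|y|)$. Indeed, either $\eta(s,|y|)=1$, or $s\le Np(0)$ and then $p(s)/p(0)=1+O(N\alpha)$.

Therefore (4.3) and (4.7) show that both $Y=X$ and $Y=DX\,a$, for any fixed vector $a$, satisfy
$$|\partial_sY-\Lambda(s,|y|)\Pi Y|\le(\partial_sI)\,|Y| .$$
Since $\Lambda\ge0$, this gives $-\partial_sI\le\partial_s\log|Y|\le\Lambda+\partial_sI$. The bounds on $|X|$ and $DX$ follow. Taking the trace in the equation for $DX$ gives the bound on $J$. The last bound in (4.6) follows from $|\partial_s(X',X_d/K)|\le(\partial_sI)|X|$.

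Finally, (4.5) follows from $W=\partial_s\log H$. ∎

### The density

Fix a smooth cutoff $0\le\zeta\le1$, equal to one on $[0,1]$ and zero on $[2,\infty)$. Prescribe the final density
$$\rho_*(y)=\kappa\,\bar\rho(y)\Big[R(|y|)\big(1+\zeta(|y|/\alpha)(\Theta(y)-1)\big)\Big]^{1/\gamma},$$
where $\kappa=1+O(\alpha)$ is chosen so that $\int\rho_*=\int\bar\rho$. Then $cR\le\rho_*^\gamma\le CR$ and $|\nabla\log\rho_*|\le C/|y|$.

Define
$$\rho(s,X(s,y))=\rho_*(y)/J(s,y),\qquad P=\rho^\gamma .\tag{4.9}$$
This density solves $\rho_t+\operatorname{div}(\rho v)=0$, has constant mass, and is positive away from the origin.

**Lemma 4.** *For $s\in[0,1]$ and dyadic $\ell$,*
$$P(s,x)\le C(RH^{-2})(s,|x|),\qquad \ell^\sigma\big(\|\nabla P\|_{L^4(S_\ell)}+\|\nabla\rho\|_{L^4(S_\ell)}\big)\le CW(s,\ell).\tag{4.10}$$
*For every $s_0>0$, $\rho(s)$ is bounded in $W^{1,d+\alpha}(\Omega)$ on $s_0\le s\le1$.*

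*Proof.* Lemma 3 gives $cK/Q^3\le J\le CKQ^3$. Since $K\ge cQ^{80}$ and $\gamma\ge1$,
$$(\rho+P)(s,X(s,y))\le C(RQ^3/K)(s,|y|).\tag{4.11}$$
Let $x=X(s,y)$, and use subscripts $x,y$ for evaluation at $|x|,|y|$. By (4.1) and (4.6), the ratio $R_y/R_x=(|x|/|y|)^\alpha$ lies between $cH_y^{-1/2}$ and $CH_y^{1/2}$. Hence
$$H_x\le CH_y^{3/2},\qquad H_y\le CH_x^2.\tag{4.12}$$
The right side of (4.11) is at most $CR_yH_y^{-5}\le CR_xH_x^{-2}$. This proves the first estimate.

For the gradient, differentiate
$$\log\rho(s,X(s,y))=\log\rho_*(y)+\alpha\int_0^s(\operatorname{div}v)(s',X(s',y))\,ds'$$
in $y$ and multiply by $DX(s)^{-1}$. The last assertion of Lemma 3 gives
$$|\nabla\log\rho|(s,X)\le CQ\Big(|y|^{-1}+\alpha\int_0^s|\nabla^2v|(s',X(s',y))\,ds'\Big).$$
From now on evaluate $R,H,Q,K$ at $(s,r)$, with $r$ dyadic. For $y\in S_r$ and $s'\le s$, we have $|X(s',y)|\ge cr/Q$ and $J(s',y)\ge cQ^{-3}$. By (4.3) and a change of variables,
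$$\alpha\|\nabla^2v(s')\circ X(s')\|_{L^4(S_r)}\le CQ^{3/2}r^{-\sigma}\big(W(s',r)+\omega(s')\big).$$
The last factor has integral at most $1+\log H\le CQ^{1/2}$. Thus $\|(\nabla\log\rho)\circ X\|_{L^4(S_r)}\le CQ^3r^{-\sigma}$. Combining this with (4.11) and the upper bound for $J$, we obtain, for $2\le q\le4$,
$$\|\nabla\rho\|_{L^q(X(S_r))}+\|\nabla P\|_{L^q(X(S_r))}\le CRK^{1/q-1}Q^8r^{d/q-1}.\tag{4.13}$$

Suppose $X(S_r)$ meets $S_\ell$. Then $\theta=\max\{\ell/r,r/\ell\}\le CKQ$. For $q=4$, the right side of (4.13) multiplied by $\ell^\sigma$ is at most
$$CRK^{-3/4}Q^8\theta^{1/2}\le CRK^{-1/8}Q^9\theta^{-1/8}\le CW(s,r)\theta^{-1/8}\le CW(s,\ell)\theta^{-1/16}.$$
Summing over $r$ proves the second estimate in (4.10).

For $q=d+\alpha$, the right side of (4.13) is at most
$$CRH^{-2}r^{-\alpha/q}\le Cs^{-2}r^{\alpha-\alpha/q}.$$
This is summable over dyadic $r$. Also, $\rho(s)$ is bounded for $s>0$, so the origin is removable for its weak gradient. ∎

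## 5. The pressure reproduces the compression

**Proposition 5.** *One can choose $N$ and $A$ so that the following holds for small $\alpha$ and every $(V,w)\in\mathcal C$. The solution $U(t)\in H^1_0$ of $\mathcal LU=\nabla P$ satisfies (4.3) in place of $V$.*

*Proof.* By Lemma 4, Lemma 1 applies with $B=CW$. The second condition in (4.3) follows as soon as $C\alpha\le1$. For the first, it suffices to prove
$$\Big|\alpha\int_{\Omega\setminus B_r}P\mathcal K+\Lambda(s,r)e_d\Big|\le\tfrac12E(s,r).\tag{5.1}$$

Introduce the model pressure
$$P^\circ(s,x)=\bar\rho(0)^\gamma RK^{-\gamma}\,\Theta(x',x_d/K),$$
with radial functions evaluated at $(s,|x|)$. It satisfies $P^\circ\le CRH^{-2}$. Integrate $P^\circ\mathcal K$ in polar coordinates, using $\alpha\,dr/r=-dR/R$. The tangential components vanish by parity. The definition of $G$ and (4.1) then give
$$\alpha\int_{\{r<|x|<D,\ x_d>0\}}P^\circ\mathcal K=-\Lambda(s,r)e_d .$$
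On the sphere of radius $r'$, the domain and the half-space differ in a set of angular measure $O(r')$. Replacing the half-ball by $\Omega$ therefore costs $O(\alpha)$.

It remains to bound $\alpha\int_{\Omega\setminus B_r}|P-P^\circ||x|^{-d}\,dx$. We split the region into three parts. Quantities without subscripts are evaluated at $(s,r)$.

*The part $|x|>\alpha^2$.* Since $P+P^\circ\le CR_x$, its contribution is at most $C\alpha\log(1/\alpha)$.

*The part $H_x>N$.* This part is empty unless $H>N$. In that case $\eta=1$ and $1/s\le2W$. Its contribution is at most
$$C\int_{1+sR'>N}\frac{dR'}{(1+sR')^2}=\frac C{sN}\le\frac CN\,E .$$

*The part $|x|\le\alpha^2$, $H_x\le N$.* Write $x=X(s,y)$. By (4.12), $H_y,Q_y,K_y\le C_N$. So $|x|/|y|$ lies between $C_N^{-1}$ and $C_N$, and in particular $|y|\le\alpha$. The ratios $R_y/R_x$, $H_y/H_x$ and $K_y/K_x$ differ from one by at most $C_N\alpha$. For small $\alpha$, (4.5) then gives $I\le3m\eta_x/A$.

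Insert the last two bounds of (4.6) into (4.9), and use $|\Theta(a)-\Theta(y)|\le C|a-y|/|y|$. We get
$$|P-P^\circ|(s,x)\le C_NR_x(I+\alpha)\le C_NR_x\,\eta_x/A .$$
In this part $\eta_x\le\eta$ and $R_x=H_xW_x\le NW$. Its contribution is therefore at most
$$\frac{C_N\eta}A\int_1^{NW}dR'\le\frac{C_N}A\,E .$$

Altogether, the left side of (5.1) is at most
$$\Big(\frac CN+\frac{C_N}A\Big)E+C\alpha\log(1/\alpha).$$
Recall that $E\ge\frac12N^{-A}$. Choosing $N$, then $A$, then $\alpha$ proves (5.1). ∎

From now on $N$ and $A$ are fixed.

## 6. Inertia and capillarity

We now use the physical time $t$, and write $\dot f=f_t+v\cdot\nabla f$ and $\rho_0=\rho|_{t=0}$. By Lemma 4 and (4.4),
$$\|\rho(t)\|_{12}+\|P(t)\|_4+\|\rho_0\|_\infty\le C,\qquad \int_0^\alpha(1+\|\nabla v\|_4^2)\,dt\le2\alpha^{1/2}.\tag{6.1}$$
Since the mass is fixed and positive, we have the uniform Poincaré inequality
$$\|f\|_{H^1}\le C\Big(\|\nabla f\|_2+\Big|\int\rho f\Big|\Big).$$

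Define
$$f_0=\frac{\Delta\bar\phi}{\bar\rho}-\frac{\int\rho_0\Delta\bar\phi/\bar\rho}{\int\rho_0},\qquad
\bar a=\frac{\mathcal L\bar u-\nabla\bar\rho^\gamma-\Delta\bar\phi\nabla\bar\phi}{\bar\rho}.$$
Let $\phi_0$ and $u_0\in H^1_0$ solve
$$\Delta\phi_0=\rho_0f_0,\quad \partial_n\phi_0=0,\quad \int\phi_0=\int\bar\phi,\qquad
\mathcal Lu_0=\nabla\rho_0^\gamma+\Delta\phi_0\nabla\phi_0+\rho_0\bar a .\tag{6.2}$$

**Proposition 6.** *For every $(V,w)\in\mathcal C$, consider the system*
$$\rho\dot\phi=\Delta\mu,\qquad \rho\mu=-\Delta\phi+\rho\Psi'(\phi),\qquad \rho\dot u-\mathcal Lu+\nabla P=-\Delta\phi\nabla\phi,\tag{6.3}$$
*with data $(\phi_0,u_0)$ and the boundary conditions of (1.1). It has a solution on $(0,\alpha)$ satisfying*
$$\|\phi\|_{L^\infty W^{2,4}}+\|\mu\|_{L^\infty H^1}+\|\dot\phi\|_{L^2H^1}+\|u\|_{L^\infty W^{1,4}}+\|\sqrt\rho\,\dot u\|_{L^\infty L^2}+\|\dot u\|_{L^2H^1_0}\le C.\tag{6.4}$$
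*The solution is unique among those for which these norms are finite.*

*Proof.* Fix $T'<\alpha$. On $[0,T']$ the density is bounded and $\nabla v\in L^2L^\infty$. So the forward flow $Z(t,\cdot)$ of $v$ is uniformly bi-Lipschitz there. We use Galerkin bases of the form $\psi_i\circ Z(t)^{-1}$. These functions have zero material derivative. Their mass matrix is constant and positive definite, and their stiffness matrix is $H^1$ in time. We use the identities
$$\frac d{dt}\int\rho f=\int\rho\dot f,\qquad \frac d{dt}\int f=\int(\dot f+f\operatorname{div}v),\qquad (\nabla f)^{\boldsymbol\cdot}=\nabla\dot f-(\nabla v)^{\mathsf T}\nabla f.$$

*Step 1: construction of the phase variables.* Take for $\psi_i$ the Neumann eigenfunctions of $-\Delta\psi=\lambda\rho_0\psi$, starting with the constant. Since $\rho_0>0$ in $\Omega$, they are complete in $H^1$. Let $\pi_j$ be the orthogonal projection in $L^2(\rho_0dx)$ onto the first $j$ of them. It does not increase the Dirichlet integral.

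Solve the Galerkin equations for $(\phi_j,\mu_j)$ with $\phi_j(0)=\pi_j\phi_0$. Then
$$\Delta\phi_j(0)=\rho_0\pi_jf_0,\qquad \mu_j(0)=\pi_j\big(\Psi'(\phi_j(0))-f_0\big).$$
Hence $\|\phi_j(0)\|_{W^{2,4}}+\|\mu_j(0)\|_{H^1}\le C$.

Drop the index, and put
$$Y=1+\int\big(\tfrac12|\nabla\phi|^2+\rho\Psi(\phi)+\tfrac12|\nabla\mu|^2\big).$$
Test the first equation with $\mu$ and $\dot\mu$. Test the second equation and its time derivative with $\dot\phi$. Use $\Psi''\ge-1$ and $\int\rho\dot\phi^2=-\int\nabla\mu\cdot\nabla\dot\phi$. Young's inequality gives
$$Y(t)+\frac14\int_0^t\|\nabla\dot\phi\|_2^2\le C+C\int_0^t\!\!\int\Big(|\nabla v||\nabla\mu|^2+(1+|\nabla v|^2)|\nabla\phi|^2\Big).\tag{6.5}$$
The means are controlled by $\int\rho\dot\phi=0$ and $\int\rho\mu=\int\rho\Psi'(\phi)$. Gronwall's inequality gives bounds on $[0,T']$ independent of $j$.

Along a subsequence, $\phi_j\circ Z$ converges weakly in $H^1(0,T';H^1)$. By the second equation, $\mu_j(t)$ then converges weakly in $H^1$ for every $t$. The limit solves the first two equations in (6.3). The identities
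$$\|\nabla\phi_j\|_2^2=\int\rho(\mu_j-\Psi'(\phi_j))\phi_j,\qquad \|\nabla\mu_j\|_2^2=-\int\rho\dot\phi_j\mu_j$$
hold for the limit too. After integration in time, their right sides converge by compact embedding. So both gradients converge strongly in $L^2L^2$. They are also bounded in $L^\infty L^2$, so (6.5) passes to the limit.

*Step 2: bounds independent of $T'$.* Elliptic regularity for the limit, together with (6.1), gives
$$\|\nabla\mu\|_4\le C\|\rho\dot\phi\|_2\le C\|\nabla\dot\phi\|_2,\qquad
\|\nabla\phi\|_4\le C\|\rho(\mu-\Psi'(\phi))\|_{12/7}\le CY^{3/2}.$$
Substitute these in (6.5), using $\int|\nabla v||\nabla\mu|^2\le\|\nabla v\|_4\|\nabla\mu\|_2\|\nabla\mu\|_4$. We get
$$Y(t)+\frac18\int_0^t\|\nabla\dot\phi\|_2^2\le C+C\int_0^t(1+\|\nabla v\|_4^2)\,Y^3 .$$
By (6.1), the left side is at most $C$ when $\alpha$ is small. Thus $\phi$ is bounded, and $\|\rho(\mu-\Psi'(\phi))\|_4\le C$. This proves the bounds on $\phi,\mu,\dot\phi$ in (6.4).

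*Step 3: the velocity.* Write the last equation as
$$\rho\dot u-\mathcal Lu=-\operatorname{div}\Sigma,\qquad \Sigma=\big(P-\tfrac12|\nabla\phi|^2\big)\mathrm{Id}+\nabla\phi\otimes\nabla\phi .$$
Since $\dot P=-\gamma P\operatorname{div}v$, Step 2 and (6.1) give $\|\Sigma\|_{L^\infty L^4}+\|\dot\Sigma\|_{L^2L^2}\le C$.

Transport a Galerkin basis of $H^1_0$ whose first element spans a space containing $u_0$, and take $u_j(0)=u_0$. By (6.2),
$$\|\sqrt{\rho_0}\,\dot u_j(0)\|_2\le\|\sqrt{\rho_0}\,\bar a\|_2\le C .$$
Differentiate the Galerkin equations and test with $\dot u_j$. This gives
$$\|\sqrt\rho\,\dot u_j(t)\|_2^2+\nu\int_0^t\|\nabla\dot u_j\|_2^2\le C+C\int_0^t\!\!\int|\nabla v|^2|\nabla u_j|^2 .\tag{6.6}$$
Testing the undifferentiated equations with $u_j$ gives $\|\nabla u_j\|_2\le C(1+\|\sqrt\rho\,\dot u_j\|_2)$. Gronwall's inequality and weak compactness now produce a solution on $[0,T']$.

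As in Step 1, the identity obtained by testing with $u_j$ shows that $\nabla u_j$ converges strongly in $L^2L^2$. So (6.6) holds for the limit at almost every time. For the limit, the Lamé estimate gives
$$\|\nabla u\|_4\le C\big(\|\Sigma\|_4+\|\rho\dot u\|_{12/7}\big)\le C\big(1+\|\sqrt\rho\,\dot u\|_2\big).$$
Apply Gronwall's inequality to (6.6) again, now with coefficient $C\|\nabla v\|_4^2$. This proves the rest of (6.4), with constants independent of $T'$.

*Step 4: uniqueness.* Let $(f,g)$ be the difference of two solutions $(\phi,\mu)$. Test the first two equations with $f$ and $g$ respectively. Since both phase fields are bounded,
$$\frac12\frac d{dt}\int\rho f^2+\int\rho g^2\le C'\int\rho|f||g|$$
for some $C'$. Hence $f=g=0$. The energy identity then gives uniqueness of $u$. The solutions for different $T'$ therefore agree, and define a solution on $(0,\alpha)$. ∎

## 7. Proof of the theorem

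### The fixed point

With $U$ and $u$ from Propositions 5 and 6, define
$$\mathcal T(V,w)=(U,\,u-U).$$
Since $\mathcal L(u-U)=\rho\dot u+\Delta\phi\nabla\phi$, we have
$$\|u-U\|_{L^2W^{2,4}}\le C\big(\|\rho\|_{L^\infty L^{12}}\|\dot u\|_{L^2L^6}+1\big)\le C .$$
Also $\|\nabla u\|_{L^\infty L^4}\le C$. Hence $\mathcal T$ maps $\mathcal C$ into itself for small $\alpha$.

We check that $\mathcal T$ is weakly continuous. Let $(V_j,w_j)\rightharpoonup(V,w)$ in $\mathcal C$. By (4.10) and the continuity equation, the densities $\rho_j$ are equicontinuous on compact subsets of $[0,\alpha]\times(\overline\Omega\setminus\{0\})$. Any limit is locally in $L^\infty W^{1,4}$ there, and solves the continuity equation for $v$ with final value $\rho_*$. By the chain rule along trajectories, it is given by (4.9). Since $P_j\le CR$, it follows that $\rho_j\to\rho$ and $P_j\to P$ in $C([0,\alpha];L^{12})$. Consequently $U_j$ and the data (6.2) converge.

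By (6.4), $\partial_t\phi_j$ and $\partial_tu_j$ are bounded in $L^2L^2$. Along a subsequence, $\phi_j$ therefore converges in $C([0,\alpha];H^1)$, $u_j$ converges in $C([0,\alpha];L^2)$, and the quantities in (6.4) converge weakly. Writing
$$v_j\cdot\nabla u_j=\operatorname{div}(u_j\otimes v_j)-u_j\operatorname{div}v_j,$$
we can pass to the limit in every term of (6.3). Uniqueness in Proposition 6 identifies the limit. So $\mathcal T$ is weakly continuous.

The Schauder–Tychonoff theorem gives a fixed point. At that point $v=u$, so $(\rho,u,\phi,\mu)$ solves (1.1) on $(0,\alpha)$.

### Regularity before the singular time

Let $q=d+\alpha$ and $T'<\alpha$. In this subsection, bounds may depend on $\alpha$ and $T'$. Lemma 4 gives $\rho,P\in L^\infty(0,T';W^{1,q})$. Elliptic regularity and (6.4) give
$$u\in L^\infty H^2\cap L^2W^{2,q},\qquad \phi\in L^\infty H^3 .$$
The conditions on $\rho_t$ and $u_t=\dot u-u\cdot\nabla u$ in (1.2) follow.

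One more estimate is needed for the phase variables. Compose them with $Z$, keeping the same names. Their equations become
$$(\phi_t,\psi)_0+a(\mu,\psi)=0,\qquad (\mu-\Psi'(\phi),\psi)_0=a(\phi,\psi)\qquad(\psi\in H^1).$$
Here $(f,g)_0=\int\rho_0fg$ and $a(f,g)=\int\mathbb A\nabla f\cdot\nabla g$, with $\mathbb A=(\det DZ)DZ^{-1}DZ^{-\mathsf T}$. The matrix $\mathbb A$ is bounded and uniformly positive. The regularity of $u$ and $\dot u$ gives
$$\mathbb A_t\in L^2L^\infty\cap L^\infty L^2,\qquad \mathbb A_{tt}\in L^2L^2 .$$

Let $\delta$ be the forward difference quotient in time with step $h$, and let $a^h$ be the form at time $t+h$. Apply $\delta$ to both equations. Test the first with $\delta\mu-\delta\Psi'(\phi)$ and the second with $\delta\phi_t$. The quantity
$$\mathcal E_h=\tfrac12a^h(\delta\phi,\delta\phi)+(\delta a)(\phi,\delta\phi)$$
then satisfies
$$
\begin{aligned}
\mathcal E_h'+a^h(\delta\mu,\delta\mu)={}&\tfrac12a^h_t(\delta\phi,\delta\phi)+(\delta a_t)(\phi,\delta\phi)+(\delta a)(\phi_t,\delta\phi)\\
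&+a^h(\delta\mu,\delta\Psi'(\phi))-(\delta a)(\mu,\delta\mu-\delta\Psi'(\phi)).
\end{aligned}
$$
We know that $\nabla\phi$ is bounded, that $\mu\in L^\infty H^1$, and that $\phi,\Psi'(\phi)\in H^1(0,T';H^1)$. So $\mathcal E_h$ controls $\|\nabla\delta\phi\|_2^2$ up to an additive constant. The right side is at most
$$\tfrac12a^h(\delta\mu,\delta\mu)+b_h(t)\big(1+\|\nabla\delta\phi\|_2^2\big),$$
where $b_h$ is bounded in $L^1$ uniformly in $h$.

Let $t_0\in(0,\alpha/2)$ be a Lebesgue point of $\phi_t$ in $H^1$. Then $\mathcal E_h(t_0)$ stays bounded as $h\to0$. Apply Gronwall's inequality and let $h\to0$. The mean of $\mu_t$ is controlled by taking $\psi=1$. In the original variables, we obtain
$$\dot\phi\in L^\infty(t_0,T';H^1),\qquad \dot\mu\in L^2(t_0,T';H^1).$$
Since $\Delta\mu=\rho\dot\phi$, also $\mu\in L^\infty(t_0,T';H^3)$.

Thus the solution is strong on $[t_0,\alpha)$ for almost every $t_0$. For almost every $t_0$ its values at $t_0$ are also compatible, by (6.3), because $\sqrt\rho\,\dot u(t_0)\in L^2$ and $\dot\phi(t_0)\in H^1$. We take such a $t_0$, as small as needed below, as the initial time. Put $T=\alpha-t_0$.

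### Verification of (a)–(d)

We keep the unshifted time, so the time remaining before the singularity is $\alpha s$.

**(a)** By (4.10), $P\le CW\le C/s$. For $s\le\frac12$, choose $y\in\Omega$ with $R(|y|)=1/s$. Then $H=2$, so $J\le C$ and $P(s,X(s,y))\ge c/s$. For $s\ge\frac12$, the lower bound follows from conservation of mass.

**(b)** The upper bounds are (4.10) and (6.4). For $s>0$ we have $P\le Cs^{-2}(|x|/D)^\alpha$, so the density vanishes at the origin. It is positive elsewhere by (4.9). As $s\to0$, it converges to $\rho_*\ge cR^{1/\gamma}$ locally uniformly away from the origin.

**(c)** The mass is $\int\bar\rho$, and $\rho\le C$ for $s\ge\frac12$. The continuity equation and (6.1) give
$$\Big|\frac d{dt}\|\rho-\bar\rho\|_2^2\Big|=\Big|\int\big(\rho^2\operatorname{div}u+2\rho u\cdot\nabla\bar\rho\big)\Big|\le C\|\nabla u\|_4\le C .$$
Hence $\|\rho_0-\bar\rho\|_2^2\le\|\rho_*-\bar\rho\|_2^2+C\alpha\to0$. Since $\rho_0\le C$, the convergence holds in every $L^p$ with $p<\infty$. Elliptic estimates for (6.2) then give $\phi_0\to\bar\phi$ in $W^{2,4}$ and $u_0\to\bar u$ in $H^1$.

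By the regularity established above, $(\rho,u,\phi)$ is continuous at $t=0$ in $L^2\times H^1\times H^2$. Choose $t_0$ so that its value at $t_0$ is within $\alpha$ of its value at $0$ in this norm.

**(d)** If $\bar\phi$ is constant, then $\phi_0=\bar\phi$, and $(\bar\phi,\Psi'(\bar\phi))$ solves the first two equations of (6.3). Uniqueness gives $\phi\equiv\bar\phi$. ∎
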